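\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\newtheorem{quest}[theo]{Question}
\theoremstyle{remark}\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rot}{rot}

\title[Internal waves in algebraic domains]{Finiteness of eigenfrequencies for internal waves in algebraic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Poincar\'e--Sobolev equation of internal waves in a plane domain bounded by a smooth algebraic Jordan curve. We prove that, unless the curve is an ellipse, the number of eigenfrequencies is finite and bounded in terms of the degree. For convex domains other than ellipses, we deduce that wave attractors occur at an open and dense set of frequencies.
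\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Small two-dimensional motions of a rotating or uniformly stratified fluid in a bounded domain $\Omega\subset\R^2$ obey the Poincar\'e--Sobolev equation
\[
\partial_\tau^2\Delta u+\partial_y^2u=0,\qquad u|_{\partial\Omega}=0,
\]
where $\tau$ is time (see \cite{So,DWZ}). A number $\lambda\in(0,1)$ is an \textbf{eigenfrequency} if $\partial_y^2u=\lambda^2\Delta u$ has a nonzero solution in $H^1_0(\Omega)$. It goes back to Aleksandryan \cite{Al} that in an ellipse the eigenfrequencies are dense and the eigenfunctions are complete (see also \cite{CL}), and that an arbitrarily small change of the boundary can destroy completeness.

This leaves the problem of deciding which other domains behave like the ellipse. We solve it for smooth algebraic boundaries, with no assumption of convexity, symmetry, genericity or closeness to an ellipse.

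\begin{theo}\label{main}
For every $d\ge3$ there is an integer $N(d)$ with the following property. If $\Omega$ is bounded by a real analytic Jordan curve contained in an irreducible algebraic curve of degree $d$, then $\Omega$ has at most $N(d)$ eigenfrequencies.
\end{theo}

An eigenfunction gives a continuum of polygons inscribed in the boundary. We rule out such families by letting a Galois group act on the inscribed broken lines.

\subsection{The spectrum of an algebraic domain}

\subsubsection{The Poincar\'e operator}
The equation can be written $\partial_\tau^2u+Au=0$, where $A=\Delta^{-1}\partial_y^2$ is bounded and self-adjoint on $H^1_0(\Omega)$ for the Dirichlet inner product. The spectrum of $A$ is always $[0,1]$, by a result of Ralston \cite{Ra}. The endpoints are not eigenvalues, so the eigenvalues are the squares of the eigenfrequencies.

\subsubsection{Algebraic domains}
We call $\Omega$ an \textbf{algebraic domain} if it is bounded by a real analytic Jordan curve on which a nonzero polynomial vanishes. By analyticity, such a polynomial of least degree is irreducible over $\C$. Its degree is $2$ for an ellipse, and at least $3$ otherwise. Since completeness of the eigenfunctions forces the eigenvalues to be dense in the spectrum, Theorem \ref{main} has the following consequence.

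\begin{coro}
For an algebraic domain $\Omega$, the following are equivalent:
\begin{itemize}
\item $\Omega$ is an ellipse;
\item the eigenfunctions of $A$ span a dense subspace of $H^1_0(\Omega)$;
\item $A$ has infinitely many distinct eigenvalues.
\end{itemize}
\end{coro}

The bound in Theorem \ref{main} has to depend on $d$: in \ref{examples} we give non-elliptic algebraic domains with arbitrarily many eigenfrequencies. Nor does the theorem extend to piecewise algebraic boundaries, since a rectangle with sides parallel to the axes has a complete set of eigenfunctions.

\subsection{The convex case}

We will always use the parameter and the coordinates
\[
t=\frac{\lambda}{\sqrt{1-\lambda^2}},\qquad z=x+ty,\qquad w=x-ty,
\]
in which the eigenvalue equation reads $\partial_z\partial_wu=0$. If $\Omega$ is strictly convex, let $\sigma_t$ be the involution of $\partial\Omega$ that exchanges the points with the same value of $x+ty$. The circle homeomorphism $b_t=\sigma_t\circ\sigma_{-t}$ is the \textbf{chess billiard}. Its role in the Dirichlet problem was studied by John \cite{Jo} and Arnold \cite{Ar}. Its attracting periodic orbits are the wave attractors of Maas and Lam \cite{ML}, whose spectral theory was developed by Colin de Verdi\`ere and Saint-Raymond \cite{CS} and, in bounded domains, by Dyatlov, Wang and Zworski \cite{DWZ}.

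Following \cite{DWZ}, we call $\lambda$ \textbf{Morse--Smale} if $z$ and $w$ each have exactly two critical points on $\partial\Omega$, both nondegenerate, if $b_t$ has periodic points, and if all of these are hyperbolic. In \cite{DWZ} this is a hypothesis. For algebraic domains we show that it holds on a large set.

\begin{theo}\label{convex}
Let $\Omega$ be a convex algebraic domain of degree $d\ge3$.
\begin{enumerate}
\item With at most $N(d)$ exceptions, every rational number in $(0,1)$ is the rotation number of $b_t$ on a nontrivial interval of values of $t$.
\item The Morse--Smale frequencies are open and dense in $(0,1)$.
\item The absolutely continuous spectrum of $A$ is $[0,1]$.
\end{enumerate}
\end{theo}

The direction of gravity is fixed in this statement, so only one parameter varies. The related question of Genin, Khesin and Tabachnikov \cite{GKT} on characterizing ellipses involves all pairs of directions.

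\subsection{Polygons inscribed in a complex curve}

Let $X\subset\C^2$ be an irreducible algebraic curve of degree $d\geq 3$, with arbitrary singularities, and let $t\in\C^*$. The \textbf{characteristic lines} form two families: the $z$-lines $\{z=v\}$ and the $w$-lines $\{w=v\}$. We call $v$ the value of the line.

\begin{defi}
A point of $X$ is \textbf{ordinary} if $X$ is smooth at this point and transverse to both characteristic lines through it. The graph $\G_t$ has the characteristic lines as vertices. Each ordinary point is an edge, joining the two characteristic lines through it.
\end{defi}

The graph $\G_t$ is bipartite and has no multiple edges. Its cycles are polygons inscribed in $X$ with characteristic sides. When $X$ has degree two in each of $z$ and $w$, Burskii and Zhedanov \cite{BZ} related the closing of these polygons to Poncelet's porism. In that case a vertex of the polygon determines the next one. In general there are $d-1$ choices at each step, and both theorems above rest on the following statement.

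\begin{theo}\label{polygons}
There is an integer $N(d)$ such that, for every irreducible curve $X\subset\C^2$ of degree $d\ge3$ and for all $t\in\C^*$ with at most $N(d)$ exceptions, $\G_t$ has only finitely many cycles of each length.
\end{theo}

The Galois action on the generic part of such a graph was studied by Krishnamoorthy \cite{Kr}, who also considered finite invariant sets and invariant differentials of correspondences. The conflict between cycles and transitivity on long walks is an idea of Tutte \cite{Tu}. The passage from a failure of transitivity to an equality of splitting fields is in the spirit of a lemma of Fried \cite{Fr}. We prove the versions of these arguments that we need.

\subsection{Beyond the algebraic case}

Our proof uses the whole complex curve, and it does not answer the following question.

\begin{quest}
Is there a domain bounded by a $C^\infty$ Jordan curve, other than an ellipse, in which the eigenfunctions of $A$ are complete?
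\end{quest}

\subsection{Structure of the paper}

Section \ref{sec:tools} collects some facts about plane curves. In section \ref{sec:cycles} we show that an infinite family of cycles forces some line tangent to $X$ to lie in a small component of $\G_t$. In section \ref{sec:trans} we show that these components are infinite for transcendental $t$, and we deduce Theorem \ref{polygons}. Theorems \ref{main} and \ref{convex} are proved in section \ref{sec:waves}.

\section{Tools for the study of the graph}\label{sec:tools}

In sections \ref{sec:tools} to \ref{sec:trans}, $X=\{P=0\}$, where $P\in\C[x,y]$ is irreducible of degree $d\ge3$. We write $\overline X$ for the compact Riemann surface of $X$, and call its points \textbf{places}. Let $k_0\subset\C$ be the algebraic closure of the field generated by the coefficients of $P$. It is countable.

\subsection{Exceptional lines and branch lines}

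A characteristic line is \textbf{exceptional} if it contains a point of $X$ that is not ordinary. At such a point, the derivative of $P$ in one of the two characteristic directions vanishes. By B\'ezout's theorem, the number of exceptional lines is at most
\[
e=4d(d-1).
\]
The line $\{z=v\}$ is a \textbf{branch line} if $v$ is a critical value of $z:\overline X\to\C\cup\{\infty\}$, and similarly for $w$. By a \textbf{tangent line} we mean a characteristic line that is tangent to $X$ at a smooth point. Tangent lines are branch lines.

\subsection{Generic points}

Let $k\subset\C$ be a countable algebraically closed field containing $k_0$. A point of $X$ is \textbf{generic over $k$} if it is not in $k^2$. We will use two standard facts. An isomorphism between countable subfields of $\C$ extends to an automorphism of $\C$; in particular, $\Aut(\C/k)$ is transitive on the generic points of $X$. Moreover, the fixed field of $\Aut(\C/K)$ is $K$ for every countable subfield $K$.

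\subsection{Admissible parameters}

\begin{defi}
The parameter $t\in\C^*$ is \textbf{admissible} if:
\begin{enumerate}
\item every characteristic line meets $X$ in $d$ points of $\C^2$, counted with multiplicity;
\item each of the two families contains a tangent line;
\item the maps $z$ and $w$ on $\overline X$ both have monodromy group $S_d$.
\end{enumerate}
\end{defi}

Put $Q(z,y)=P(z-ty,y)$. For the $z$-lines, the first condition says that $Q$ has degree $d$ in $y$; its leading coefficient is then constant. The monodromy group of $z$ is the Galois group of $Q$ over $\C(z)$. The line $\{z=v\}$ is a branch line exactly when $Q$ does not split over $\C((z-v))$. Thus, for admissible $t$, a line that is not exceptional has degree $d$ in $\G_t$ and is not a branch line.

\begin{lemma}\label{admissible}
Every $t\notin k_0$ is admissible.
\end{lemma}

\begin{proof}
We treat $z$; the case of $w$ follows by changing the sign of $t$. The asymptotic directions of $X$ are defined over $k_0$, which gives (1).

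The function $m=dx/dy$ on $\overline X$ is nonconstant and defined over $k_0$. It takes the value $-t$, and can only do so at points of $X$ that are generic over $k_0$. These points are smooth, which gives (2).

By the uniform position lemma \cite[Ch.~III, \S1]{ACGH}, the monodromy group of the intersection of an irreducible plane curve with a general line is the full symmetric group. So $Q$ has Galois group $S_d$ over $k_0(t,z)$. Let $k$ be the algebraic closure of $k_0(t)$. The monodromy group of $z$ is the Galois group of $Q$ over $k(z)$. It is normal in $S_d$, because $k(z)$ is a Galois extension of $k_0(t,z)$. In characteristic zero, the tangent at a generic point has simple contact there and meets $X$ transversally at smooth points elsewhere. Hence this normal subgroup contains a transposition, and it equals $S_d$.
\end{proof}

\begin{rem}
Pirola and Schlesinger \cite{PS} prove a more general result on the projections with full monodromy.
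\end{rem}

\section{Infinite families of cycles}\label{sec:cycles}

In this section $t$ is admissible. A \textbf{walk} of length $n$ is a sequence $(\ell_0,\dots,\ell_n)$ of vertices of $\G_t$ in which consecutive terms are adjacent and $\ell_{i+1}\ne\ell_{i-1}$.

\subsection{The Galois action on walks}

\begin{prop}\label{sync}
Assume that $\G_t$ has infinitely many cycles of some length. Then there are an even integer $M>0$ and one of the two families, say $\F$, with the following property. If a walk starts in $\F$ and its length is a multiple of $M$, then its first vertex is a branch line if and only if its last vertex is.
\end{prop}

\begin{proof}
Let $k$ be the algebraic closure of $k_0(t)$, and let $G=\Aut(\C/k)$. Call a characteristic line generic if its value is not in $k$. The generic lines form a union of components of $\G_t$. In this subgraph all degrees equal $d$, and the edges are the points generic over $k$. The group $G$ acts on it, preserves the two families, and is transitive on the edges. By admissibility, the stabilizer of a vertex induces all permutations of its $d$ neighbours.

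The cycles of a given length form a constructible set, which is uncountable if it is infinite. So there is a cycle of generic lines.

\emph{Step 1: an equality of fields.} For a generic walk $\gamma=(\ell_0,\dots,\ell_n)$ with $n\ge1$, let $I(\gamma)$ be the set of neighbours of $\ell_0$ other than $\ell_1$. Let $J(\gamma)$ be the set of neighbours of $\ell_n$ other than $\ell_{n-1}$. Both have $d-1\ge2$ elements. Consider the property
\begin{itemize}
\item[$(H_n)$] for every generic walk $\gamma$ of length $n$, the stabilizer of $\gamma$ in $G$ induces the whole group $\Sym(J(\gamma))$.
\end{itemize}
Reversing the walk, $(H_n)$ gives the same conclusion for $I(\gamma)$. The property $(H_1)$ holds. If $(H_1),\dots,(H_{n-1})$ hold, then $G$ is transitive on the generic walks of length $n$ that start in a given family. This is false when $n$ is the length of a generic cycle, because changing the last vertex of a closed walk gives a walk that is not closed.

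So there is $n\ge1$ such that $(H_1),\dots,(H_n)$ hold and $(H_{n+1})$ fails. Write a walk for which it fails as $(\ell,\gamma)$, where $\gamma$ has length $n$ and $\ell\in I=I(\gamma)$. Put $J=J(\gamma)$. The stabilizer of $\gamma$ induces a subgroup
\[
H\subset\Sym(I)\times\Sym(J)
\]
that projects onto both factors. The kernel of the second projection is therefore a normal subgroup of $\Sym(I)$. If it were nontrivial, it would be transitive on $I$. Every permutation of $J$ would then come from an element of $H$ that fixes $\ell$, contrary to the choice of $(\ell,\gamma)$.

Thus the second projection is an isomorphism. So is the first, since $|I|=|J|$. An element of $G$ that fixes $\gamma$ therefore fixes $I$ pointwise if and only if it fixes $J$ pointwise. Taking fixed fields, we get
\begin{equation}\label{fields}
k(\gamma,I(\gamma))=k(\gamma,J(\gamma)),
\end{equation}
where each field is generated by the values of the lines listed. Let $\F$ be the family in which $\gamma$ starts. By transitivity, \eqref{fields} holds for all generic walks of length $n$ that start in $\F$.

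\emph{Step 2: arbitrary walks.} Consider any walk of length $n$ in $\G_t$ that starts in $\F$, with values $v_0,\dots,v_n$. Its edges are ordinary points. By the implicit function theorem, there are power series
\[
v_i(s)=v_i+c_is+\cdots,\qquad c_i\ne0,\qquad v_0(s)=v_0+s,
\]
such that consecutive lines with these values meet on $X$. They form a walk $\gamma(s)$ over the field of Puiseux series in $s$.

The algebraic closure of $k(v_0(s))$ in that field embeds in $\C$ over $k$, and the embedding takes $\gamma(s)$ to a generic walk. Hence \eqref{fields} holds for $\gamma(s)$. The left side of \eqref{fields} lies in $\C((s))$ exactly when the first line of the original walk is not a branch line. Since $\C((v_n(s)-v_n))=\C((s))$, the right side lies in $\C((s))$ exactly when the last line is not a branch line.

This proves the required equivalence for walks of length $n$ starting in $\F$. If $n$ is odd, reversing shows that it holds for all walks of length $n$. In both cases, cutting a walk into pieces of length $n$ proves the proposition with $M=2n$.
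\end{proof}

\subsection{The component of a branch line}

We have no control on $M$. The next argument gives a conclusion that does not depend on it. Fix an integer $r$ with $2^r>e$, and put $C(d)=e\,d^{\,r+3}$.

\begin{prop}\label{small}
If $t$ is admissible and $\G_t$ has infinitely many cycles of some length, then some tangent line lies in a component of $\G_t$ with at most $C(d)$ vertices.
\end{prop}

\begin{proof}
Take $M$ and $\F$ from Proposition \ref{sync}. Consider a component with more than $C(d)$ vertices. Since $\F$ contains a tangent line, it is enough to show that this component contains no branch line of $\F$.

At most $C(d)$ vertices lie within distance $r+2$ of the exceptional ones. So the component contains adjacent vertices $\ell\in\F$ and $\ell'$, both at distance greater than $r+1$ from every exceptional vertex.

We first check that every edge leaving $\ell$ or $\ell'$ begins arbitrarily long walks. Such an edge begins at least $2^r$ walks of length $r+1$. If the lengths of the walks beginning with it were bounded, each of these would extend to a walk that ends at a vertex of degree one, hence at an exceptional vertex. As $2^r>e$, two distinct walks beginning with the given edge would have the same endpoint. Some walk beginning with that edge would then enter a cycle, and it could go round this cycle indefinitely, a contradiction.

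Now take two walks of the same length $n$ that start at the same vertex $a\in\{\ell,\ell'\}$ and end in $\F$. Since $d\ge3$, some edge at $a$ is the first edge of neither. Through this edge we can prolong both walks backwards by the same walk, until their length is a multiple of $M$. The common starting vertex is then in $\F$, because $M$ is even. By Proposition \ref{sync}, either both endpoints are branch lines or neither is. We write $\beta(a,n)=1$ in the first case and $\beta(a,n)=0$ in the second.

Let $n$ be even. Using a walk that begins with $(\ell,\ell')$, and then one that begins with $(\ell',\ell)$, we find
\[
\beta(\ell,n+2)=\beta(\ell',n+1)=\beta(\ell,n).
\]
Hence $\beta(\ell,n)=\beta(\ell,0)=0$. Every vertex of $\F$ in the component is the endpoint of a walk of even length from $\ell$, so none of them is a branch line.
\end{proof}

\section{The transcendental case}\label{sec:trans}

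\subsection{Generic components}

\begin{lemma}\label{generic}
If $t\notin k_0$, then $\G_t$ has at most countably many finite components.
\end{lemma}

\begin{proof}
Call a pair $(t,p)\in\C^*\times X$ generic if $k_0(t,p)$ has transcendence degree two over $k_0$. For fixed $t\notin k_0$, all but countably many components of $\G_t$ contain an edge $p$ with $(t,p)$ generic. So it suffices to show that the component of $p$ is infinite for such pairs.

Generic pairs are dense in $\C^*\times X$ for the usual topology. They are all conjugate under $\Aut(\C/k_0)$, so their components all have the same size. It is therefore enough to find, for each $n$, a nonempty open set of pairs whose component has more than $n$ vertices.

Exchanging $x$ and $y$ amounts to replacing $t$ by $1/t$. Since $d\ge3$, we may thus assume that $P$ has degree at least two in $y$. Near a suitable $x_0$, the smooth part of $X$ contains two holomorphic graphs $y=y_1(x)$ and $y=y_2(x)$ with $y_1(x_0)\ne y_2(x_0)$.

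Let $t\neq0$ be small and $\xi$ close to $x_0$. The line $\{w=\xi\}$ meets the first graph at an ordinary point, where $z=\xi+2ty_1(\xi)+O(t^2)$. The $z$-line through this point meets the second graph at an ordinary point, where
\[
w=\xi+2t\bigl(y_1(\xi)-y_2(\xi)\bigr)+O(t^2).
\]
For $t$ small enough, $\xi$ and its first $n$ images under this map are distinct. They are values of $w$-lines in one component.
\end{proof}

\subsection{The components of tangent lines}

A finite component containing a tangent line will give a differential equation with separated variables for $X$. The symmetry $t\mapsto-t$ is what makes the two sides of this equation match.

\begin{prop}\label{infinite}
If $t\notin k_0$, then every tangent line lies in an infinite component of $\G_t$.
\end{prop}

\begin{proof}
\emph{Step 1: local orders.} With $m=dx/dy$ as before, we have
\[
\frac{dz}{dw}=\frac{m+t}{m-t}.
\]
Let $T_z=\{m=-t\}$ and $T_w=\{m=t\}$. These are the finite sets of points of contact of the tangent $z$-lines and of the tangent $w$-lines. They consist of points generic over $k_0$. The finite critical values of $m$ lie in $k_0$, so $dz/dw$ has simple zeros on $T_z$, simple poles on $T_w$, and no other zeros or poles. At $p\in T_z$, the functions $z-z(p)$ and $w-w(p)$ vanish to orders $2$ and $1$. At $p\in T_w$ these orders are exchanged.

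At a place above a singular point or at infinity, $x$ and $y$ have Laurent expansions with coefficients in $k_0$. Since $t\notin k_0$, no cancellation occurs in $x\pm ty$. Thus $z-z(p)$ and $w-w(p)$ vanish to the same order at each place above a singular point $p$. At each place at infinity, $z$ and $w$ have poles of the same order.

\emph{Step 2: a differential equation.} Let $\Gamma$ be the group of automorphisms of $\C$ that fix $k_0$ pointwise and send $t$ to $\pm t$. It acts on $\G_t$, and the elements that send $t$ to $-t$ exchange the two families. Any two points of $T_z\cup T_w$ are conjugate over $k_0$. An automorphism taking one to the other lies in $\Gamma$, since it commutes with $m$. So $\Gamma$ is transitive on $T_z\cup T_w$.

Suppose that one tangent line has a finite component. Then they all do, and the union $O$ of these components is finite and invariant under $\Gamma$. Put
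\[
R(z)=\prod_{\{z=v\}\in O}(z-v),\qquad S(w)=\prod_{\{w=v\}\in O}(w-v).
\]
By invariance, $R$ and $S$ have the same degree $\nu\ge1$. We compute the order of $R(z)/S(w)$ at each place.
\begin{itemize}
\item At an ordinary point, both characteristic lines are in $O$ or neither is. The order is $0$.
\item A singular point is fixed by $\Gamma$, and some element of $\Gamma$ exchanges the two lines through it. Again both are in $O$ or neither is. By Step 1, the order is $0$ at every place above it.
\item At infinity the order is $0$, by Step 1 and the equality of the degrees.
\item At a point of $T_z$, the order is $1$ if the $w$-line through it is in $O$, and $2$ otherwise. By transitivity, this number $j\in\{1,2\}$ does not depend on the point, and the order on $T_w$ is $-j$.
\end{itemize}
So $R(z)/S(w)$ is a constant multiple of $(dz/dw)^j$. After multiplying $S$ by a constant, we have on $\overline X$
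\begin{equation}\label{ode}
\frac{(dz)^j}{R(z)}=\frac{(dw)^j}{S(w)}.
\end{equation}

\emph{Step 3: the case $\nu\le j$.} If $\nu=j$, comparing the two sides of \eqref{ode} at a place at infinity shows that $R$ and $S$ have the same leading coefficient.

For $\nu=j=1$, equation \eqref{ode} then says that $R(z)/S(w)$ is constant. For $\nu=j=2$, write locally $z=a+b\cos\theta$ and $w=a'+b'\cos\theta'$, where $a\pm b$ and $a'\pm b'$ are the roots of $R$ and $S$. The equation becomes $d\theta'=\pm d\theta$. For $\nu=1$ and $j=2$, it says that $\sqrt{R(z)}$ is locally an affine function of $\sqrt{S(w)}$.

In each case an open piece of $X$ lies on a line or a conic. This contradicts $d\ge3$.

\emph{Step 4: the case $\nu>j$.} The functions
\[
\varphi(z)=\Bigl(\int_\infty^zR(\zeta)^{-1/j}\,d\zeta\Bigr)^{j},\qquad
\psi(w)=\Bigl(\int_\infty^wS(\zeta)^{-1/j}\,d\zeta\Bigr)^{j}
\]
are single-valued and holomorphic near $\infty$, where they vanish to order $\nu-j$. Fix a closed disc $D$ around $\infty$ on which they are defined and have no other zero. Take $j$-th roots in \eqref{ode}, integrate from a place at infinity, and raise to the power $j$. This gives $\varphi(z)=\psi(w)$ on a neighbourhood $U$ of the places at infinity. We choose $U$ so that $z$ and $w$ map it into $D$.

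For small $\e\ne0$, consider the finite nonempty set of lines
\[
\bigl\{\{z=v\}:v\in D,\ \varphi(v)=\e\bigr\}\ \cup\ \bigl\{\{w=v\}:v\in D,\ \psi(v)=\e\bigr\}.
\]
Their values tend to $\infty$ as $\e\to0$, so they meet $X$ only inside $U$. By the identity $\varphi(z)=\psi(w)$, this set is a union of components of $\G_t$. Different values of $\e$ give disjoint sets. So $\G_t$ has uncountably many finite components, contrary to Lemma \ref{generic}.
\end{proof}

\subsection{From transcendental to arbitrary parameters}

\begin{proof}[Proof of Theorem \ref{polygons}]
Consider the pairs $(P,t)$ with $P$ irreducible of degree $d$ and $t\in\C^*$. Let $\mathcal B$ be the set of those for which $t$ is not admissible, or some tangent line lies in a component of $\G_t$ with at most $C(d)$ vertices.

This set is constructible. Indeed, by Chevalley's theorem, it suffices to describe it with finitely many polynomial equations, negations and quantifiers over $\C$. This is clear for the irreducibility of a polynomial of bounded degree, and for conditions (1) and (2) of admissibility. It is also clear for the existence of a set of at most $C(d)$ lines that contains a tangent line and is closed under adjacency. Given (1), condition (3) for $z$ is equivalent to the irreducibility of the resolvent
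\[
\prod_{\pi\in S_d}\Bigl(T-\sum_{i=1}^dU_i\,y_{\pi(i)}\Bigr)\in\C[z,T,U_1,\dots,U_d],
\]
where the $y_i$ are the roots of $Q(z,\cdot)$. This polynomial has bounded degree, and its coefficients are rational functions of $(P,t)$. The same applies to $w$.

By Lemma \ref{admissible} and Proposition \ref{infinite}, the fibre of $\mathcal B$ over each $P$ lies in the countable field $k_0$ attached to $P$. A countable constructible set is finite, and the finite fibres of a constructible set have bounded cardinality. Let $N(d)$ be such a bound. For $(P,t)\notin\mathcal B$, Proposition \ref{small} shows that $\G_t$ has finitely many cycles of each length.
\end{proof}

\section{Consequences for internal waves}\label{sec:waves}

\subsection{From eigenfunctions to cycles}

We now prove the first result of the introduction.

\medskip
\noindent\textbf{Theorem \ref{main}.} \emph{An algebraic domain of degree $d\ge3$ has at most $N(d)$ eigenfrequencies.}

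\begin{proof}
Let $X$ be the irreducible complex curve containing $\partial\Omega$. Let $u\ne0$ be a real eigenfunction with parameter $t$. By Theorem \ref{polygons}, it is enough to find uncountably many cycles in $\G_t$.

We work in the plane of $(z,w)$. A \textbf{chord} is a connected component of the intersection of $\Omega$ with a real characteristic line. The form $u_z\,dz$ is closed and $\Omega$ is simply connected. So we can write $u=F-G$ with
\[
F_z=u_z,\quad F_w=0,\qquad G_z=0,\quad G_w=-u_w.
\]
On each small coordinate rectangle in $\Omega$, $F$ is an $H^1$ function of $z$ and $G$ is an $H^1$ function of $w$. Hence $F$ and $G$ are continuous in $\Omega$, the function $F$ is constant on $z$-chords, and $G$ is constant on $w$-chords.

All but finitely many points of $\partial\Omega$ are ordinary. An ordinary point $p$ is an endpoint of exactly one chord of each family. Near $p$ we have $F=f(z)$ and $G=g(w)$. The functions $f$ and $g$ are $H^1$ on full neighbourhoods of $z(p)$ and $w(p)$, because both chords enter $\Omega$ transversally. So $u$ extends continuously to the boundary near $p$, where it must vanish. Thus $F$ and $G$ have a common boundary value $h$, which is locally absolutely continuous on the set of ordinary points.

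Let $s$ be arclength on $\partial\Omega$, and let $L(s)$ be the length of the $z$-chord ending at $s$. A disc of fixed radius is internally tangent to $\partial\Omega$ at each point. Hence $L(s)\ge c\,|z'(s)|$ for some $c>0$. Along a $z$-chord, $F_z$ is constant, and $h'=F_z\,z'$ at its endpoints. Since every chord has two endpoints,
\[
\int_{\partial\Omega}|h'|^2\,ds\le\frac1c\int_{\partial\Omega}F_z^2\,L\,|z'|\,ds=\frac2c\int_\Omega u_z^2\,dz\,dw<\infty.
\]
Moreover $h'$ is not almost everywhere zero. Otherwise $F_z$ and $G_w$ would vanish almost everywhere, and $u$ would be zero. The area formula gives
\[
0<\int_\R\#h^{-1}(a)\,da=\int_{\partial\Omega}|h'|\,ds<\infty.
\]
So $h^{-1}(a)$ is finite and nonempty for uncountably many $a$.

Discard the finitely many values that $h$ takes on exceptional lines. For a remaining $a$ and for $p\in h^{-1}(a)$, the other endpoints of the two chords at $p$ are ordinary and belong to $h^{-1}(a)$. Therefore $h^{-1}(a)$ is the edge set of a finite subgraph of $\G_t$ in which every vertex has degree at least two. Such a subgraph contains a cycle, and different values of $a$ give different cycles.
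\end{proof}

\subsection{Wave attractors}

We will use the following theorem of Dyatlov, Wang and Zworski \cite{DWZ}, which they state for the unitarily equivalent operator $\partial_y^2\Delta^{-1}$ on $H^{-1}(\Omega)$. Let $\Omega$ be a bounded simply connected domain with $C^\infty$ boundary. If every frequency in an open interval $\mathcal J\subset(0,1)$ is Morse--Smale, then the spectrum of $A$ in $\{\lambda^2:\lambda\in\mathcal J\}$ is purely absolutely continuous.

\begin{proof}[Proof of Theorem \ref{convex}]
An analytic Jordan curve contains no segment, so $\Omega$ is strictly convex. As $t$ increases, the $z$-lines turn counterclockwise and the $w$-lines turn clockwise. Hence $\sigma_t(p)$ moves strictly counterclockwise and $\sigma_{-t}(p)$ strictly clockwise. Since $\sigma_t$ reverses orientation, $b_t(p)$ moves strictly counterclockwise.

Identify $\partial\Omega$ with $\R/\mathbb Z$, and let $B_t$ be the continuous family of lifts of $b_t$ with $B_0=\mathrm{id}$. For $0<t<\infty$ the map $b_t$ has no fixed point, and it tends to the identity as $t\to\infty$. So $\rot(B_t)$ is continuous and nondecreasing, with limits $0$ and $1$.

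(1) Suppose that $\rot(B_t)$ takes the value $m/q\in(0,1)$ only at $t_0$. Then $B_t^q<\mathrm{id}+m$ for $t<t_0$, and $B_t^q>\mathrm{id}+m$ for $t>t_0$. Thus $b_{t_0}^q=\mathrm{id}$, and the group generated by $\sigma_{t_0}$ and $\sigma_{-t_0}$ is finite. Each of its orbits that avoids the exceptional lines is a cycle of $\G_{t_0}$. By Theorem \ref{polygons}, this happens for at most $N(d)$ values of $t_0$.

(2) Remove the finitely many $t$ for which a characteristic line touches $\partial\Omega$ at a point of zero curvature. On the remaining set, $\sigma_{\pm t}(p)$ is smooth in $(t,p)$ by the Morse lemma with parameters. Its velocity in $t$ is nonzero when $\sigma_{\pm t}(p)\ne p$. The two involutions have no common fixed point, so $\partial_tB_t>0$, and hence $\partial_tB_t^q>0$ for all $q\ge1$.

In a strictly increasing family, the rotation number cannot be constant and irrational on an interval \cite[\S11.1]{KH}. Together with (1), this shows that the open intervals on which it is constant and rational have dense union.

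On such an interval, with value $m/q$, the set $\{(t,p):B_t^q(p)=p+m\}$ is a smooth curve. The regular values of its projection to $t$ are the parameters at which all periodic points are hyperbolic. They are dense by Sard's theorem. The Morse--Smale condition is open, since hyperbolic periodic points persist and the circle is compact.

(3) The spectrum of $A$ is $[0,1]$. By (2) and the theorem quoted above, it is purely absolutely continuous on an open dense subset. The absolutely continuous spectrum is closed, so it equals $[0,1]$.
\end{proof}

\subsection{Domains with many eigenfrequencies}\label{examples}

Let $n\ge3$ and let $\e\ne0$ be small. The curve
\[
x^2+y^2+\e\operatorname{Re}(x+iy)^n=1
\]
has a component of positive curvature close to the unit circle. This component has the symmetries of a regular $n$-gon and is not a circle. So it bounds an algebraic domain that is not an ellipse.

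For $t=\tan(l\pi/n)$, with $l$ an integer and $0<l<n/2$, the involutions $\sigma_{\pm t}$ are restrictions of Euclidean reflections fixing the origin. They preserve the nonconstant function $x^2+y^2$ on the boundary. Since the critical points of $z$ and $w$ on the boundary are nondegenerate, this function can be written both as $f(z)$ and as $g(w)$, with $f$ and $g$ analytic. Then $f(z)-g(w)$ is a nonzero eigenfunction. The domain therefore has at least the $\lfloor(n-1)/2\rfloor$ eigenfrequencies $\sin(l\pi/n)$.

\end{document}
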